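\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Li}{\mathscr{L}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Av}{Av}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{definition}[prop]{Definition}

\title{Logarithmic rate of quantum ergodicity for chaotic billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an averaged Egorov theorem for piecewise smooth billiards, valid up to the Ehrenfest time. We deduce that the quantum variance is $O(1/\log\lambda)$ for Sinai billiards with finite horizon, and $O(\log\log\lambda/\log\lambda)$ for those with infinite horizon and for every Bunimovich stadium. On an arbitrary table, a classical rate of ergodicity yields an explicit quantum rate.
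\end{abstract}
\maketitle

This paper concerns the speed at which eigenfunctions of chaotic billiards equidistribute. Let $X$ be the plane or a flat two-torus. A \emph{table} is a relatively compact domain $\Omega\subset X$ whose boundary is Lipschitz and consists of finitely many arcs or closed curves, each $C^\infty$ up to its endpoints. We write $\Sigma$ for the set of endpoints. The billiard flow $\varphi_t$ is defined almost everywhere on $S=\overline\Omega\times\mathbb{S}^1$ and preserves the normalized Liouville measure $\Li$.

Fix any orthonormal basis of Dirichlet eigenfunctions, $-\Delta u_j=\lambda_j^2u_j$, and let $N(\lambda)\asymp\lambda^2$ be the number of $\lambda_j\leq\lambda$. An \emph{observable} is a classical pseudo-differential operator $A$ of order $0$ whose kernel has compact support in $\Omega\times\Omega$. We denote its principal symbol by $a\in C_c^\infty(\Omega\times\mathbb S^1)$, and set $\bar a=\int a\,d\Li$. The \emph{quantum variance} is
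\[
V_A(\lambda)=\frac{1}{N(\lambda)}\sum_{\lambda_j\leq\lambda}\big|\langle Au_j,u_j\rangle-\bar a\big|^2 .
\]
If the flow is ergodic, then $V_A(\lambda)\to0$. This was proved by G\'erard and Leichtnam \cite{GL} for convex $C^{1,1}$ domains, and by Zelditch and Zworski \cite{ZZ} for piecewise smooth ones. Averaging over $j$ is necessary: Hassell \cite{Ha} showed that almost every stadium has a sequence of eigenfunctions which does not equidistribute. See \cite{No} for a recent survey.

In the absence of a boundary, a rate has been known since 1994.

\begin{theorem*}[Zelditch \cite{Ze}]
On a closed manifold of negative curvature, $V_A(\lambda)=O(1/\log\lambda)$.
\end{theorem*}

Schubert \cite{Sc} extended this to other smooth Hamiltonians. Anantharaman and Rivi\`ere \cite{AR} obtained large deviation bounds in the Anosov case. For billiards, the rate has been studied numerically in detail \cite{BSS,Ba}, but the proofs in \cite{GL,ZZ} are qualitative. To our knowledge, no rate has been established for the two standard chaotic examples, which we now recall.

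A \emph{Sinai table} is the complement, in a torus, of finitely many disjoint closed convex scatterers with smooth boundary of positive curvature. Its horizon is \emph{finite} if every line meets the interior of a scatterer, and \emph{infinite} if some line misses all of them. A \emph{stadium} is the interior of the convex hull of two distinct discs of equal radius.

\begin{theorem}\label{thm:main}
Let $A$ be an observable on $\Omega$.
\begin{enumerate}
\item If $\Omega$ is a Sinai table with finite horizon, then
\[
V_A(\lambda)=O\Big(\frac1{\log\lambda}\Big).
\]
Moreover, for each $\varepsilon>0$ there is $\beta>0$ such that only $O(\lambda^{2-\beta})$ of the $\lambda_j\leq\lambda$ satisfy $|\langle Au_j,u_j\rangle-\bar a|>\varepsilon$.
\item If $\Omega$ is a stadium, or a Sinai table with infinite horizon, then
\[
V_A(\lambda)=O\Big(\frac{\log\log\lambda}{\log\lambda}\Big).
\]
\end{enumerate}
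\end{theorem}

Part (2) also covers a square with an interior disc removed. Indeed, odd reflection turns its eigenbasis into part of an eigenbasis of a torus with four discs removed.

Part (1) is the full analogue of Zelditch's bound. Part (2) falls short of it by a factor $\log\log\lambda$, which comes from the slow classical mixing caused by bouncing balls and corridors. The power rates suggested by \cite{BSS,Ba} remain open.

For other tables we have an effective form of the quantum ergodicity theorem. Put $a_T=T^{-1}\int_0^Ta\circ\varphi_{-t}\,dt$.

\begin{theorem}\label{thm:general}
For every table and every observable there is a constant $C$ such that, for all large $\lambda$ and all $T\geq1$,
\[
V_A(\lambda)\leq C\Big(\|a_T-\bar a\|_{L^2(\Li)}^2+\frac{T}{\log\lambda}\Big).
\]
\end{theorem}

Both results come from a long time Egorov theorem. Its error is governed by the proportion of very unstable orbits,
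\[
m(T,\Lambda)=\Li\Big\{z\in\supp a:\ \int_0^T\|d\varphi_t(z)\|\,dt>\Lambda\Big\}.
\]
Below, $\nu_j$ is the Husimi measure of $u_j$ on $S$, defined in section \ref{sec:measures}.

\begin{theorem}\label{thm:egorov}
For every table and every observable there are $c\in(0,1/2)$ and $C$ such that, for all large $\lambda$ and all $0\leq t\leq\lambda^c$,
\[
\frac1{\lambda^2}\sum_{\lambda/2<\lambda_j\leq\lambda}\Big|\langle Au_j,u_j\rangle-\int a\circ\varphi_{-t}\,d\nu_j\Big|\leq C\big(\lambda^{-c}+m(t+3,\lambda^{2c})\big).
\]
\end{theorem}

Long time Egorov theorems for smooth flows \cite{BR} start from a uniform exponential bound on the derivatives of the flow. Billiards have no such bound, because a collision at angle $\alpha$ from the normal can expand by a factor of order $1/\cos\alpha$. For the baker's map, which is discontinuous but has constant expansion, Degli Esposti, Nonnenmacher and Winn \cite{DNW} obtained a logarithmic rate by removing a neighbourhood of the discontinuities. We do the same, and must in addition control the accumulated effect of nearly grazing collisions. We do this on average, by counting trajectories.

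On the quantum side we construct no parametrix. All the reflections are absorbed in one test function, to which we apply a single commutator estimate. This estimate is a quantitative form of the transport equation of \cite{GL}. We prove it by reflecting the eigenfunction across the boundary, which produces an equation with Lipschitz coefficients. That device is familiar from Strichartz estimates, see \cite{BlSS}.

Section 1 proves Theorem \ref{thm:egorov}, and section 2 deduces Theorems \ref{thm:main} and \ref{thm:general}. The bounds on $m$ are in the appendix. Constants may depend on $\Omega$ and $A$.

\section{An Egorov theorem with reflections}

Throughout this section $h=1/\lambda$ is small and $\lambda/2<\lambda_j\leq\lambda$. We set $E_j=h^2\lambda_j^2$, and write
\[
\Av x_j=h^2\sum_{\lambda/2<\lambda_j\leq\lambda}x_j .
\]
The $u_j$ are extended by zero to $X$. Note that $\|h\nabla u_j\|\leq1$.

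\subsection{Phase space measures}\label{sec:measures}

Fix a real radial $\gamma\in C_c^\infty(\R^2)$, supported in the unit disc, with $\|\gamma\|_{L^2}=1$. For $v\in L^2(X)$, define
\begin{gather*}
\gamma_x(y)=h^{-1/2}\gamma\Big(\frac{y-x}{\sqrt h}\Big),\qquad \psi_{x,\xi}(y)=\gamma_x(y)e^{i\xi\cdot(y-x)/h},\\
d\mu_v=(2\pi h)^{-2}|\langle v,\psi_{x,\xi}\rangle|^2\,dx\,d\xi .
\end{gather*}
By Plancherel's formula, the $x$-marginal of $\mu_v$ has density $\|\gamma_xv\|^2$. In particular $\mu_v$ has mass $\|v\|^2$. It is also \emph{local}: over a set $U$, it depends only on the restriction of $v$ to the $\sqrt h$-neighbourhood of $U$, and its mass there is at most the squared norm of that restriction.

Let $\Op$ be the semi-classical Weyl quantization. We use only the standard calculus \cite[chapters 4 and 9]{Zw}, in which remainders are controlled by finitely many derivatives. There is an integer $k$ such that the following hold for smooth symbols $b$ supported in a fixed compact set. Operator norms are taken on $L^2$.
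\begin{itemize}
\item[(a)] $\langle\Op(b)v,v\rangle=\int b\,d\mu_v+O(h^{1/2}\|b\|_{C^k}\|v\|^2)$.
\item[(b)] If $p$ is a polynomial of degree at most $2$ in $\xi$, with coefficients bounded by $M$ in $C^k$, then
\[
\Op(b)\Op(p)-\Op(bp)\quad\text{and}\quad\tfrac ih[\Op(p),\Op(b)]-\Op(\{p,b\})
\]
are $O(hM\|b\|_{C^k})$.
\item[(c)] Under a fixed change of coordinates, acting unitarily on half-densities, $\Op(b)$ becomes the quantization of the transformed symbol, up to $O(h\|b\|_{C^k})$.
\item[(d)] On $\R^2$, the kernel of $\Op(b)$ is $O\big(\|b\|_{C^k}h^{-2}(1+|y-y'|/h)^{-4}\big)$.
\end{itemize}
For (a), recall that $\int b\,d\mu_v=\langle\Op(b*w_h)v,v\rangle$. Here $w_h$ is the Wigner function of $\psi_{0,0}$, a Schwartz function at scale $\sqrt h$ with integral $1$.

Let $\Omega_\eta$ be the set of points of $\Omega$ at distance less than $\eta$ from $\partial\Omega$.

\begin{lemma}\label{lem:collar}
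For $\eta\geq h$, we have $\Av\big(\|u_j\|^2_{L^2(\Omega_\eta)}+\|h\nabla u_j\|^2_{L^2(\Omega_\eta)}\big)\leq C\eta$.
\end{lemma}

\begin{proof}
The Dirichlet heat kernel is bounded by that of $X$. At time $h^2$ this gives $\sum_{\lambda_j\leq\lambda}|u_j(x)|^2\leq Ch^{-2}$. As $\Omega_\eta$ has area $O(\eta)$, the bound for the first term follows. The second follows from Caccioppoli's inequality
\[
\|h\nabla u_j\|^2_{L^2(\Omega_\eta)}\leq C(1+h^2\eta^{-2})\|u_j\|^2_{L^2(\Omega_{2\eta})}.\qedhere
\]
\end{proof}

Fix $\chi\in C_c^\infty((0,\infty);[0,1])$ equal to $1$ on $[1/4,2]$. We define the positive measure $\nu_j$ on $S$ by
\[
\int f\,d\nu_j=\int_{\Omega\times\R^2}f(x,\xi/|\xi|)\,\chi(|\xi|)\,d\mu_{u_j}.
\]

\begin{lemma}\label{lem:nu}
The measures $\nu_j$ have the following properties.
\begin{enumerate}
\item $\nu_j(S)\leq1$, and $\Av\nu_j\leq C\Li$ as measures.
\item $\Av(1-\nu_j(S))=O(h^{1/2})$.
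\item $\langle Au_j,u_j\rangle=\int a\,d\nu_j+O(h^{1/2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Bessel's inequality gives $\sum_j|\langle u_j,\psi_{x,\xi}\rangle|^2\leq1$, hence (1).

If $x\in\Omega\setminus\Omega_{2\sqrt h}$, then $(-h^2\Delta-E_j)(\gamma_xu_j)=-[h^2\Delta,\gamma_x]u_j$. Taking the squared norm and integrating in $x$, we find
\[
\int_{x\in\Omega\setminus\Omega_{2\sqrt h}}(|\xi|^2-E_j)^2\,d\mu_{u_j}\leq Ch .
\]
By locality, $1-\nu_j(S)\leq Ch+\|u_j\|^2_{L^2(\Omega_{3\sqrt h})}$. Now (2) follows from Lemma \ref{lem:collar}.

For (3), take $\zeta\in C_c^\infty(\Omega)$ equal to $1$ near both projections of the support of the kernel of $A$. Since $(-h^2\Delta-E_j)\zeta u_j=O_{L^2}(h)$, we have $\zeta u_j=\chi(|hD|)\zeta u_j+O_{L^2}(h)$. Also $A\chi(|hD|)=\Op(\chi a)+O(h)$. We conclude with (a) and locality.
\end{proof}

\subsection{A commutator estimate}

Set $\omega(x)=c_0\min(1,\dist(x,\Sigma))$ and
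\[
\mathcal U=\{x\in X:\ \dist(x,\partial\Omega)<\omega(x)\}.
\]
The boundary has no cusps. We may therefore fix $c_0\in(0,1)$ so that each point of $\mathcal U$ has a unique nearest boundary point, which is not in $\Sigma$. Let $s$ be the arclength parameter of that point, and let $r$ be the signed distance to it, positive in $\Omega$. By prolonging each arc slightly, we see that the coordinates $(s,r)$ are restrictions of finitely many fixed smooth charts. Their derivatives are thus bounded on $\mathcal U$.

\begin{definition}
Let $Q\geq2$. A continuous function $B:S\to\R$ is \emph{$Q$-admissible} if:
\begin{itemize}
\item $B(x,\theta)=B(x,\theta')$ when $x\in\partial\Omega\setminus\Sigma$ and $\theta'$ is the mirror image of $\theta$;
\item $B(x,\theta)=0$ when $\dist(x,\Sigma)<1/Q$;
\item on $\Omega\times\mathbb S^1$, the functions $B$ and $\theta\cdot\nabla_xB$ are locally Lipschitz, and they and their gradients are bounded by $Q$.
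\end{itemize}
\end{definition}

\begin{prop}\label{prop:comm}
There are $\kappa,C>0$ such that every $Q$-admissible $B$ satisfies
\[
\Av\Big|\int\theta\cdot\nabla_xB\,d\nu_j\Big|\leq CQ^Ch^\kappa .
\]
\end{prop}

\begin{proof}
In this proof, $\lesssim$ and $O(\cdot)$ may hide a fixed power of $Q$. We use two scales,
\[
\epsilon=h^\kappa,\qquad\eta=\epsilon^{2k+2},
\]
where $\kappa>0$ is so small that $h^{1/2}\eta^{-2k}\leq\epsilon$. We may assume that $Q\epsilon$ is smaller than any given constant, since otherwise the claim is trivial. Put
\[
b(x,\xi)=\chi(|\xi|)|\xi|^{-1}B(x,\xi/|\xi|),\qquad g=\xi\cdot\nabla_xb .
\]
We have to show that
\begin{equation}\label{eq:goal}
\Av\Big|\int_{\Omega\times\R^2}g\,d\mu_{u_j}\Big|\lesssim\epsilon .
\end{equation}

\emph{Localization.} Split $b$ by a smooth partition of unity in $x$, at scale $1/Q$, with $O(Q^2)$ terms. Each piece, and the corresponding $g$, is still Lipschitz with norm $\lesssim1$. So we may assume that $b$ is supported over the middle half of a square $U$ of side comparable to $1/Q$, of one of two kinds. Either $U\subset\Omega$, or $U\subset\mathcal U$ is a square in the coordinates $(s,r)$, centred on $\{r=0\}$.

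We treat the second kind. For the first, the same argument applies in Cartesian coordinates, with no reflection and no boundary layer.

\emph{Reflection.} The Euclidean metric is $dr^2+J^2ds^2$, with $J$ smooth and positive. On $U\cap\{r\geq0\}$, the function $w=J^{1/2}u_j$ is smooth, vanishes at $r=0$, and solves $Pw=E_jw$. Here
\[
P=(hD_r)^2+hD_s\,\Gamma\,hD_s+h^2V,\qquad\Gamma=J^{-2},
\]
and $V$ is smooth and real. Extend $\Gamma$ and $V$ to $\{r\geq0\}$ with bounded derivatives, and then evenly in $r$. Extend $w$ oddly in $r$. Then $w\in H^2(U)$ and $Pw=E_jw$ on all of $U$. The coefficient $\Gamma$ is now only Lipschitz in $r$.

Write $b$ and $g$ in the canonical coordinates $(s,r,\sigma,\rho)$, and extend both so that they are invariant under $(r,\rho)\mapsto(-r,-\rho)$. The mirror condition says that the extension of $b$ is continuous, and so it is Lipschitz. With $p=\rho^2+\Gamma\sigma^2$, we have $\frac12\{p,b\}=g$ on both sides of $\{r=0\}$.

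Let $b_\epsilon$ be the convolution of $b$ with a smooth approximate identity supported in the ball of radius $\epsilon$. Then
\begin{equation}\label{eq:moll}
\begin{gathered}
\|b_\epsilon\|_{C^1}\lesssim1,\qquad\|b_\epsilon\|_{C^{k+1}}\lesssim\epsilon^{-k},\\
\tfrac12\{p,b_\epsilon\}=g+O(\epsilon)\quad\text{on }\{|r|>\epsilon\}.
\end{gathered}
\end{equation}
The last estimate holds because $g$ and the Hamiltonian vector field of $p$ are Lipschitz on each side of $\{r=0\}$.

Let $W=\Op(b_\epsilon)$, which is self-adjoint. Take $\zeta\in C_c^\infty(U)$, even in $r$ and equal to $1$ on the concentric square $\frac34U$, and put $v=\zeta w$. Then $\|v\|+\|h\nabla v\|\lesssim1$. The function $(P-E_j)v=[P,\zeta]w$ is $O_{L^2}(h)$ and vanishes on $\frac34U$. By (b), $W(P-E_j)v=O_{L^2}(h^2\epsilon^{-k})$. Therefore
\begin{equation}\label{eq:zero}
h^{-1}\langle[P,W]v,v\rangle=O(h\epsilon^{-k}).
\end{equation}
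The term $h^2V$ contributes $O(h\epsilon^{-k})$ to the left side, so we drop it.

\emph{The Lipschitz part.} Let $\Gamma_\eta(s,r)=\Gamma(s,\eta\,\vartheta(r/\eta))$, where $\vartheta$ is smooth, even and positive, and $\vartheta(r)=|r|$ for $|r|\geq1$. Then $\|\Gamma_\eta\|_{C^1}\lesssim1$ and $\|\Gamma_\eta\|_{C^{k+1}}\lesssim\eta^{-k}$. The difference $q=\Gamma-\Gamma_\eta$ is uniformly Lipschitz, is $O(\eta)$, and is supported in $\{|r|\leq\eta\}$.

Put $v_1=hD_sv$. Since $[hD_s,W]=-ih\Op(\partial_sb_\epsilon)$,
\[
\langle[hD_s\,q\,hD_s,W]v,v\rangle=\langle[q,W]v_1,v_1\rangle+O(h\eta\epsilon^{-k}).
\]
The kernel of $[q,W]$ is that of $W$ multiplied by $q(y)-q(y')$. This factor is $O(|y-y'|)$, and it vanishes unless $y$ or $y'$ lies in $\{|r|\leq\eta\}$. By (d) and Schur's test,
\[
|\langle[q,W]v_1,v_1\rangle|\lesssim h\epsilon^{-k}\|v_1\|\,\|v_1\|_{L^2(|r|\leq\eta)} .
\]
Lemma \ref{lem:collar} and the Cauchy--Schwarz inequality now give
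\begin{equation}\label{eq:rough}
\Av h^{-1}\big|\langle[hD_s\,q\,hD_s,W]v,v\rangle\big|\lesssim\epsilon^{-k}\eta^{1/2}=\epsilon .
\end{equation}

\emph{The smooth part.} What remains of $P$ has Weyl symbol $\rho^2+\Gamma_\eta\sigma^2$, up to a bounded potential times $h^2$. Let $F=\frac12\{\rho^2+\Gamma_\eta\sigma^2,b_\epsilon\}$. Then $|F|\lesssim1$ and $\|F\|_{C^k}\lesssim\eta^{-2k}$. From (a), (b), \eqref{eq:zero} and \eqref{eq:rough} we obtain
\begin{equation}\label{eq:F}
\Av\Big|\int F\,d\mu_v\Big|\lesssim\epsilon ,
\end{equation}
where $\mu_v$ is formed in the coordinates $(s,r)$.

Using cutoffs in $r/\epsilon$, write $F=F_++F_-+F_0$. Here $F_\pm$ is supported in $\{\pm r\geq2\epsilon\}$ and equals $F$ on $\{\pm r\geq3\epsilon\}$. By locality,
\[
\Big|\int F_0\,d\mu_v\Big|\lesssim\|u_j\|^2_{L^2(\Omega_{4\epsilon})}.
\]
In $\int F_+\,d\mu_v$ we may replace $v$ by $v\mathbf 1_{r>0}$, which is the half-density $\zeta u_j$. We return to Cartesian coordinates by (a) and (c), and then apply \eqref{eq:moll} and locality. This gives
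\[
\int F_+\,d\mu_v=\int_{\Omega\times\R^2}g\,d\mu_{u_j}+O\big(\epsilon+\|u_j\|^2_{L^2(\Omega_{4\epsilon})}\big).
\]
Since $v$ is odd and $\gamma$ is radial, $\mu_v$ is invariant under $(r,\rho)\mapsto(-r,-\rho)$. So is $g$, and hence the same formula holds for $F_-$. Adding the three terms, we deduce \eqref{eq:goal} from \eqref{eq:F} and Lemma \ref{lem:collar}.
\end{proof}

\subsection{Regular orbits}

We measure the distance to the corners and to the grazing directions by
\[
\mathfrak d(x,\theta)=\min\big(\omega(x),\ r(x)+|\theta\cdot\nabla r(x)|\big),
\]
where the second entry is omitted outside $\mathcal U$. This function is Lipschitz and is unchanged by reflections. It is therefore uniformly Lipschitz along orbits. Also $\Li\{\mathfrak d<\delta\}=O(\delta^2)$.

An orbit which enters $\{\mathfrak d<\delta\}$ spends the next $\delta$ units of time in $\{\mathfrak d<C\delta\}$. By Fubini's theorem and the invariance of $\Li$,
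\begin{equation}\label{eq:singular}
\Li\Big\{z:\ \min_{0\leq t\leq T+3}\mathfrak d(\varphi_tz)<\delta\Big\}\leq C(T+1)\delta .
\end{equation}

We call $z\in\supp a$ \emph{$(\delta,T)$-regular} if its orbit is defined on $[0,T+3]$, satisfies $\mathfrak d\geq\delta$ there, and
\[
\int_0^{T+3}\|d\varphi_t(z)\|\,dt\leq\delta^{-1}.
\]
The next lemma says that these bounds along one orbit control a polynomially small neighbourhood of it, however many collisions occur.

\begin{lemma}\label{lem:regular}
Let $\delta$ be small, let $0\leq T\leq1/\delta$, and let $z$ be $(\delta,T)$-regular. If $|y-z|<3\delta^{25}$, then the orbit of $y$ is defined on $[0,T]$, stays at distance at least $\delta/2$ from $\Sigma$, and has only transversal collisions. At all times $t\in[0,T]$ other than collision times,
\[
\|d\varphi_t(y)^{-1}\|\leq\delta^{-15}.
\]
\end{lemma}

\begin{proof}
While the orbit of $z$ is in $\overline{\Omega_{\delta/2}}$, it is in $\mathcal U$ and $|\dot r|\geq\delta/2$. The sign of $\dot r$ can then change only at a collision, from negative to positive. Hence each passage through this layer contains exactly one collision, and lasts between $\delta$ and $2$.

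Choose times $0=t_0<\dots<t_n$, with $T\leq t_n\leq T+2$ and $n\leq C\delta^{-2}$, such that each step is either one such passage or a free flight of length at most $1$ outside the layer. Put $z_i=\varphi_{t_i}z$ and $\Phi_i=\varphi_{t_i-t_{i-1}}$.

We claim that, for a small constant $c_1$, the map $\Phi_i$ is smooth on the ball of radius $c_1\delta^3$ about $z_{i-1}$, with second derivatives $O(\delta^{-3})$. This is clear for a free flight. For a passage, the line issued from a point $(x,\theta)$ of the ball satisfies $\dot r\leq-\delta/4$ until it meets the boundary. The meeting occurs within $O(c_1\delta^2)$ of the original collision. Its time $\tau$ solves $r(x+\tau\theta)=0$, so the first and second derivatives of $\tau$ are $O(\delta^{-1})$ and $O(\delta^{-3})$. The reflected line is within $O(c_1\delta^2)$ of the original one, so it has $\dot r\geq\delta/4$ until the end of the step. This proves the claim. It also shows that the flow over any initial part of a step has differential $O(\delta^{-1})$.

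There is no collision in $[t_i,t_i+\delta/2)$. Thus $\|d\varphi_{t_i}(z)\|\leq2\|d\varphi_t(z)\|$ on this interval, and regularity gives $\|d\varphi_{t_i}(z)\|\leq4\delta^{-2}$. A $3\times3$ matrix $L$ of determinant $\pm1$ satisfies $\|L^{-1}\|\leq\|L\|^2$. Hence the matrices
\[
L_{l,i}=d\varphi_{t_l}(z)\,d\varphi_{t_i}(z)^{-1}
\]
have norm at most $M:=C\delta^{-6}$. We may assume that $M$ also bounds $n$, the second derivatives of the $\Phi_i$, and $(c_1\delta^3)^{-1}$.

We now show by induction on $l$ that, on the ball $|y-z|\leq M^{-4}/4$, the map $y\mapsto y_l=\Phi_l\circ\dots\circ\Phi_1(y)$ is defined and its differential $D_l$ has norm at most $2M$. Suppose this holds for all $i<l$. Then $|y_i-z_i|\leq2M|y-z|<1/M$ for these $i$, so $y_l$ is defined. Moreover
\[
D_l=L_{l,0}+\sum_{i=1}^lL_{l,i}\big(d\Phi_i(y_{i-1})-d\Phi_i(z_{i-1})\big)D_{i-1}.
\]
It follows that $\|D_l\|\leq M+4M^5|y-z|\leq2M$, which completes the induction.

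For small $\delta$, this ball contains the one in the statement. Including a last partial step, we get $\|d\varphi_t(y)\|=O(\delta^{-7})$. The inverse is therefore $O(\delta^{-14})$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:egorov}}

By Lemma \ref{lem:nu}(3), it suffices to estimate $\Av|\int(a-a\circ\varphi_{-t})\,d\nu_j|$, and we may assume that $a$ is real. Let $\delta=\lambda^{-2c}$, with $c$ to be chosen. Let $\mathcal G$ be the set of $(\delta,t)$-regular points, and put
\[
f(z)=a(z)\max\big(0,\ 1-\delta^{-25}\dist(z,\mathcal G)\big).
\]
Then $f=a$ on $\mathcal G$. Since $t\leq\lambda^c$, estimate \eqref{eq:singular} gives
\begin{equation}\label{eq:cut}
\|a-f\|_{L^1(\Li)}\leq C\big(\lambda^{-c}+m(t+3,\lambda^{2c})\big).
\end{equation}

Let $U$ be the open $2\delta^{25}$-neighbourhood of $\mathcal G$. For $0\leq\tau\leq t$, define $f_\tau=f\circ\varphi_{-\tau}$ on $\varphi_\tau(U)$, and $f_\tau=0$ elsewhere. By Lemma \ref{lem:regular}, all the collisions involved are transversal and avoid $\Sigma$. Once mirror images are identified, $\varphi_\tau$ is thus a homeomorphism of $U$ onto an open set. As $f$ has compact support in $U$, the function $f_\tau$ is continuous on $S$ and satisfies the mirror condition.

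The same lemma shows that $f_\tau$ vanishes within $\delta/2$ of $\Sigma$, and that it is locally Lipschitz in the interior with gradient $O(\delta^{-40})$. Finally, $\theta\cdot\nabla_xf_\tau=-\partial_\tau f_\tau$. Therefore
\[
B=\int_0^tf_\tau\,d\tau\qquad\text{satisfies}\qquad\theta\cdot\nabla_xB=f-f_t ,
\]
and $B$ is $\delta^{-42}$-admissible. By Proposition \ref{prop:comm},
\[
\Av\Big|\int(f-f_t)\,d\nu_j\Big|\leq C\lambda^{84Cc-\kappa}.
\]
We fix $c$ so small that the right side is $O(\lambda^{-c})$.

Almost everywhere, we have
\[
a-a\circ\varphi_{-t}=(f-f_t)+(a-f)-(a-f)\circ\varphi_{-t}.
\]
By Lemma \ref{lem:nu}(1) and the invariance of $\Li$, the last two terms contribute at most $C\|a-f\|_{L^1(\Li)}$. Together with \eqref{eq:cut}, this proves the theorem. \qed

\section{Applications}

\subsection{From time averages to eigenfunctions}

\begin{prop}\label{prop:transfer}
Let $1\leq T\leq\lambda^{c/2}$, and put $\mathcal E=\lambda^{-c/2}+m(T+3,\lambda^c)$. Then
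\[
V_A(\lambda)\leq C\big(\|a_T-\bar a\|^2_{L^2(\Li)}+\mathcal E\big).
\]
For $0<\varepsilon<1$, the proportion of $\lambda_j\leq\lambda$ with $|\langle Au_j,u_j\rangle-\bar a|>\varepsilon$ is at most
\[
C\varepsilon^{-1}\big(\Li\{|a_T-\bar a|>\varepsilon/2\}+\mathcal E\big).
\]
\end{prop}

\begin{proof}
The $\lambda_j\leq\sqrt\lambda$ form a proportion $O(1/\lambda)$ and can be ignored. We split the others into dyadic windows $(\lambda'/2,\lambda']$ with $\sqrt\lambda\leq\lambda'\leq\lambda$. It is enough to treat one window.

Average Theorem \ref{thm:egorov} over $t\in[0,T]$ and use Lemma \ref{lem:nu}(2). This gives
\[
\langle Au_j,u_j\rangle-\bar a=\int(a_T-\bar a)\,d\nu_j+R_j,\qquad\Av|R_j|\leq C\mathcal E .
\]
The $R_j$ are bounded, so also $\Av|R_j|^2\leq C\mathcal E$. By the Cauchy--Schwarz inequality and Lemma \ref{lem:nu}(1),
\[
\Av\Big|\int(a_T-\bar a)\,d\nu_j\Big|^2\leq\Av\int|a_T-\bar a|^2\,d\nu_j\leq C\|a_T-\bar a\|^2_{L^2(\Li)} .
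\]
This proves the first bound. For the second, observe that
\[
|\langle Au_j,u_j\rangle-\bar a|\leq\frac\varepsilon2+2\|a\|_\infty\,\nu_j\{|a_T-\bar a|>\varepsilon/2\}+|R_j| ,
\]
and apply Markov's inequality and Lemma \ref{lem:nu}(1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
The claim is trivial if $T\geq\log\lambda$. Otherwise Proposition \ref{prop:transfer} applies, and Lemma \ref{lem:any} gives $\mathcal E\leq CT/\log\lambda$.
\end{proof}

\subsection{Sinai tables and the stadium}

We need three results on the classical flow. For $a\in C_c^\infty(\Omega\times\mathbb S^1)$, let
\[
\mathcal C(t)=\int(a\circ\varphi_t-\bar a)\,\overline{(a-\bar a)}\,d\Li .
\]
\begin{itemize}
\item On a Sinai table with finite horizon, $\mathcal C(t)$ decays exponentially (Baladi, Demers and Liverani \cite{BDL}).
\item On the same tables, for each $\varepsilon>0$, the measure $\Li\{|a_T-\bar a|>\varepsilon\}$ decays exponentially in $T$ (Melbourne and Nicol \cite{MN}; see also \cite{RY} for the collision map).
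\item On a Sinai table with infinite horizon, and on a stadium, $\mathcal C(t)=O(1/t)$ (B\'alint, Butterley and Melbourne \cite{BBM}).
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We have
\[
\|a_T-\bar a\|^2_{L^2(\Li)}\leq\frac2T\int_0^T|\mathcal C(t)|\,dt .
\]
This is $O(1/T)$ in case (1), and $O(T^{-1}\log T)$ in case (2).

Take $T=c_2\log\lambda$ with $c_2>0$ small. On a Sinai table, Lemma \ref{lem:sinai} gives $\mathcal E=O(\lambda^{-c/2})$. On a stadium, Lemma \ref{lem:stadium} gives $\mathcal E=O(T^{-1}\log T)$. The variance bounds now follow from Proposition \ref{prop:transfer}.

In case (1), the measure $\Li\{|a_T-\bar a|>\varepsilon/2\}$ is bounded by a negative power of $\lambda$. The second part of Proposition \ref{prop:transfer} then gives the remaining assertion.
\end{proof}

\appendix

\section{Growth of the differential of a billiard flow}

We recall the form of the linearized flow \cite[chapter 3]{CM}. Use the orthonormal frame given by the direction of motion, the transverse displacement and the change of angle. Then $d\varphi_t$ fixes the first vector. On the other two it acts, up to sign, as a product of matrices
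\begin{equation}\label{eq:jacobi}
\begin{pmatrix}1&\tau\\0&1\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}1&0\\2\mathcal K/\cos\alpha&1\end{pmatrix}.
\end{equation}
The first corresponds to a flight of length $\tau$. The second corresponds to a collision at angle $\alpha$ from the normal, at a point of curvature $\mathcal K$. The curvature is positive on a scatterer. The collision map preserves the probability measure $\mathscr M$ proportional to $\cos\alpha\,ds\,d\alpha$, and $\Li$ is its normalized suspension.

\subsection{Arbitrary tables}

\begin{lemma}\label{lem:any}
On any table, $m(T,\Lambda)\leq CT/\log\Lambda$ for $T\geq1$ and $\Lambda\geq2$.
\end{lemma}

\begin{proof}
By \eqref{eq:jacobi},
\[
\log\int_0^T\|d\varphi_t\|\,dt\leq2T+\sum_i\log\Big(1+\frac C{\cos\alpha_i}\Big),
\]
where the sum runs over the collisions in $[0,T]$. The $\Li$-integral of this sum is a constant times $T\int\log(1+C/\cos\alpha)\,d\mathscr M$, which is $O(T)$. Apply Markov's inequality.
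\end{proof}

To improve on this, we compare the mean expansion with a number of trajectories. For geodesic flows this idea goes back to Berger and Bott \cite{BB}.

\subsection{Sinai tables}

\begin{lemma}\label{lem:sinai}
On a Sinai table, $m(T,\Lambda)\leq e^{CT}/\Lambda$ for $T\geq1$.
\end{lemma}

\begin{proof}
All the matrices \eqref{eq:jacobi} have non-negative entries. Let $(Y_1,Y_1')$ and $(Y_2,Y_2')$ be the images of $(1,0)$ and $(0,1)$ at time $t$. There is $\tau_0\in(0,1)$ such that orbits from $\supp a$ have no collision in $[0,\tau_0]$. At time $\tau_0$ we have $(Y_1,Y_1')\leq\tau_0^{-1}(Y_2,Y_2')$ entrywise, and positivity preserves this inequality. Moreover $Y_2$ is non-negative, increasing and convex, so $Y_2(t)$ and $Y_2'(t)$ are at most $Y_2(t+1)$. Hence
\begin{equation}\label{eq:Y}
\|d\varphi_t\|\leq C\big(1+Y_2(t+1)\big).
\end{equation}

Lift the table to the plane and fix the initial position $x$. The map sending $(\theta,t)$ to the position at time $t$ has Jacobian of absolute value $Y_2(t)$. We claim that this map is injective on the set of transversal trajectories with a given \emph{itinerary}, that is, a given sequence of scatterers $O_1,\dots,O_n$.

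The argument is classical. With the endpoints $q_0,q_{n+1}$ fixed, the length $\sum_i|q_{i+1}-q_i|$ is a convex function on $O_1\times\dots\times O_n$. At a trajectory, its gradient in $q_i$ is $2\cos\alpha_i$ times the inward unit normal of $O_i$. As the $O_i$ are strictly convex, the trajectory is the unique minimizer. This proves the claim.

The scatterers are disjoint, so a trajectory of length at most $T$ has $n=O(T)$ collisions. Round the lengths of its flights up to integers $l_i\geq1$. Then $\sum l_i=O(T)$, and there are $e^{O(T)}$ possible sequences $(l_i)$. Given $l_i$, there are $O(l_i^2)$ choices for the next scatterer. So there are $e^{O(T)}$ itineraries, and the area formula gives
\[
\int_0^T\int_{\mathbb S^1}Y_2(t)\,d\theta\,dt\leq\pi T^2e^{O(T)} .
\]
Integrating in $x$ and using \eqref{eq:Y}, we get $\int_{\supp a}\int_0^T\|d\varphi_t\|\,dt\,d\Li\leq e^{CT}$. Markov's inequality finishes the proof.
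\end{proof}

\subsection{The stadium}

We use two known results. First, a real algebraic set in $\R^d$ defined by equations of degree at most $3$ has at most $3\cdot5^{d-1}$ connected components (Milnor \cite{Mi}). Second, for the collision map of a stadium, the correlations of H\"older functions after $n$ steps are $O(1/n)$ (Chernov and Zhang \cite{CZ}).

\begin{lemma}\label{lem:stadium}
On a stadium, $m(T,\Lambda)\leq e^{CT}/\Lambda+CT^{-1}\log T$ for $T\geq2$.
\end{lemma}

\begin{proof}
Let $S_n(t)$ be the set of interior points $z$ such that $\varphi_tz$ is interior and the orbit has exactly $n$ collisions in between, all transversal and outside $\Sigma$. This set is open, and $\varphi_t$ is smooth on it. We first prove that, uniformly in $t$,
\begin{equation}\label{eq:bezout}
\int_{S_n(t)}\|d\varphi_t\|\,d\Li\leq C^{n+1}.
\end{equation}

Regard $S$ as a subset of $\R^4$, and let $H$ be one of the four coordinates of $\varphi_t$. Let $\ell$ be a curve in $S$ along which two of the three variables $x_1,x_2,\theta$ are constant. The area formula gives
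\[
\int_{\ell\cap S_n(t)}|dH|=\int_\R\#\big\{z\in\ell\cap S_n(t):\ H(z)=y,\ dH|_\ell(z)\neq0\big\}\,dy .
\]
Since $H$ is bounded, Fubini's theorem reduces \eqref{eq:bezout} to showing that the integrand on the right is at most $C^{n+1}$.

Fix one of the $4^n$ sequences of boundary arcs. Take as unknowns the initial point $z=(q_0,\theta_0)\in\R^4$, the collision points $q_i$, the outgoing directions $\theta_i$ and the flight times $\tau_i$. These are $5n+4$ real variables. We require that $q_i$ lie on the line or circle carrying the $i$-th arc, and that
\[
q_i=q_{i-1}+\tau_i\theta_{i-1},\qquad\theta_i=\theta_{i-1}-2(\theta_{i-1}\cdot\mathbf n_i)\mathbf n_i .
\]
The unit normal $\mathbf n_i$ is an affine function of $q_i$. The final point is $\big(q_n+(t-\sum\tau_i)\theta_n,\ \theta_n\big)$. Adding the equations of $\ell$ and the equation $H=y$, we obtain a system of degree at most $3$.

Near a transversal trajectory, the collision equations determine all the unknowns as functions of $z$. So each point that we are counting is an isolated solution of the system. Milnor's bound now proves \eqref{eq:bezout}.

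It remains to bound the number of collisions. Let $R$ be the radius of the two discs. At each boundary point, a tangent disc of radius $R$ fits inside the stadium. The flight following a collision at angle $\alpha$ therefore has length at least $2R\cos\alpha$. Let $n=\lceil4T/(\pi R)\rceil$. If an orbit has more than $n$ collisions in $[0,T]$, then
\[
\cos\alpha_1+\dots+\cos\alpha_n\leq\frac T{2R}\leq\frac{\pi n}8 .
\]
With respect to $\mathscr M$, this sum has mean $\pi n/4$, and its variance is $O(n\log 2n)$ by \cite{CZ}. Since flights have bounded length, the image of $\Li$ under the first collision is at most $C\mathscr M$. By Chebyshev's inequality, the orbits with more than $n$ collisions in $[0,T]$ have measure $O(T^{-1}\log T)$.

On the remaining orbits, \eqref{eq:bezout} shows that $\int_0^T\|d\varphi_t\|\,dt$ has integral at most $e^{CT}$. We conclude by Markov's inequality.
\end{proof}

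\begin{thebibliography}{BBM}

\bibitem[AR]{AR} N. Anantharaman and G. Rivi\`ere, \emph{Dispersion and controllability for the Schr\"odinger equation on negatively curved manifolds}, Anal. PDE 5 (2012).

\bibitem[BSS]{BSS} A. B\"acker, R. Schubert and P. Stifter, \emph{Rate of quantum ergodicity in Euclidean billiards}, Phys. Rev. E 57 (1998).

\bibitem[BDL]{BDL} V. Baladi, M. Demers and C. Liverani, \emph{Exponential decay of correlations for finite horizon Sinai billiard flows}, Invent. Math. 211 (2018).

\bibitem[BBM]{BBM} P. B\'alint, O. Butterley and I. Melbourne, \emph{Polynomial decay of correlations for flows, including Lorentz gas examples}, Comm. Math. Phys. 368 (2019).

\bibitem[Ba]{Ba} A. Barnett, \emph{Asymptotic rate of quantum ergodicity in chaotic Euclidean billiards}, Comm. Pure Appl. Math. 59 (2006).

\bibitem[BB]{BB} M. Berger and R. Bott, \emph{Sur les vari\'et\'es \`a courbure strictement positive}, Topology 1 (1962).

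\bibitem[BlSS]{BlSS} M. Blair, H. Smith and C. Sogge, \emph{On Strichartz estimates for Schr\"odinger operators in compact manifolds with boundary}, Proc. Amer. Math. Soc. 136 (2008).

\bibitem[BR]{BR} A. Bouzouina and D. Robert, \emph{Uniform semiclassical estimates for the propagation of quantum observables}, Duke Math. J. 111 (2002).

\bibitem[CM]{CM} N. Chernov and R. Markarian, \emph{Chaotic billiards}, Math. Surveys Monogr. 127, Amer. Math. Soc., 2006.

\bibitem[CZ]{CZ} N. Chernov and H.-K. Zhang, \emph{Improved estimates for correlations in billiards}, Comm. Math. Phys. 277 (2008).

\bibitem[DNW]{DNW} M. Degli Esposti, S. Nonnenmacher and B. Winn, \emph{Quantum variance and ergodicity for the baker's map}, Comm. Math. Phys. 263 (2006).

\bibitem[GL]{GL} P. G\'erard and \'E. Leichtnam, \emph{Ergodic properties of eigenfunctions for the Dirichlet problem}, Duke Math. J. 71 (1993).

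\bibitem[Ha]{Ha} A. Hassell, \emph{Ergodic billiards that are not quantum unique ergodic}, with an appendix by the author and L. Hillairet, Ann. of Math. 171 (2010).

\bibitem[MN]{MN} I. Melbourne and M. Nicol, \emph{Large deviations for nonuniformly hyperbolic systems}, Trans. Amer. Math. Soc. 360 (2008).

\bibitem[Mi]{Mi} J. Milnor, \emph{On the Betti numbers of real varieties}, Proc. Amer. Math. Soc. 15 (1964).

\bibitem[No]{No} S. Nonnenmacher, \emph{Quantum ergodicity and semiclassical measures: mathematical results}, arXiv:2606.12098.

\bibitem[RY]{RY} L. Rey-Bellet and L.-S. Young, \emph{Large deviations in non-uniformly hyperbolic dynamical systems}, Ergodic Theory Dynam. Systems 28 (2008).

\bibitem[Sc]{Sc} R. Schubert, \emph{Upper bounds on the rate of quantum ergodicity}, Ann. Henri Poincar\'e 7 (2006).

\bibitem[Ze]{Ze} S. Zelditch, \emph{On the rate of quantum ergodicity. I. Upper bounds}, Comm. Math. Phys. 160 (1994).

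\bibitem[ZZ]{ZZ} S. Zelditch and M. Zworski, \emph{Ergodicity of eigenfunctions for ergodic billiards}, Comm. Math. Phys. 175 (1996).

\bibitem[Zw]{Zw} M. Zworski, \emph{Semiclassical analysis}, Grad. Stud. Math. 138, Amer. Math. Soc., 2012.

\end{thebibliography}

\end{document}
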